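\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Intrinsic approximation beyond the Ramanujan bound]{Intrinsic Diophantine approximation on the two-sphere beyond the Ramanujan bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ramanujan bound implies that the rational points of odd denominator $q$ on $S^2$
equidistribute in all caps of radius $q^{-1/4+\eps}$. We prove that for almost
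all odd $q$, and for almost all primes $q$, they equidistribute in all caps of
radius $q^{-2/7+\eps}$. We also prove that every fixed point of the sphere is
approximated to within $q^{-1/2+\eps}$ for almost all odd $q$. This gives a
Dirichlet theorem, with the optimal exponent, for arbitrary sets of odd denominators.
\end{abstract}

\maketitle

\section{Introduction}

Write $S^2$ for the unit sphere in $\bR^3$. We ask how well its points can be
approximated by rational points which themselves lie on $S^2$. By the Dirichlet
theorem of Kleinbock and Merrill \cite{KM}, every $\alpha\in S^2$ is within
$O(N^{-1/2})$ of such a point with denominator at most $N$. On spheres of
dimension at least three, Gorodnik and Ouaggag \cite{GO} have recently found limit
laws for the unusually good approximations to a random point. In both results
all denominators up to a given height are available at once. Here we prescribe the
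denominator, and we study the opposite extreme, the point which is approximated worst.

The rational points with denominator exactly $q$ form the set
$$
\cR(q):=\big\{p/q\;:\;p\in\bZ^3 \text{ primitive},\ \|p\|=q\big\}.
$$
It is empty for even $q$ and has $q^{1+o(1)}$ elements for odd $q$. For odd $q$ we put
$$
d_q(\alpha):=\min_{x\in\cR(q)}\|\alpha-x\|
\qquad\text{and}\qquad
\rho(q):=\max_{\alpha\in S^2}d_q(\alpha).
$$
The known bounds for the covering radius $\rho(q)$ are
\begin{equation}\label{eq:known}
q^{-1/2-\eps}\ll_\eps\rho(q)\ll_\eps q^{-1/4+\eps}.
\end{equation}
The lower bound comes from comparing areas, and its exponent is expected to be the
true one. The upper bound comes from the estimate of Lubotzky, Phillips and
Sarnak \cite{LPS} for the Hecke operators on $S^2$, and so from the
Ramanujan bound proved by Deligne. That estimate cannot be improved, and as far as
we know no exponent larger than $1/4$ has been obtained along any infinite
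sequence of denominators.

Our main result passes this barrier for almost all denominators. Let
$B(\alpha,r):=\{x\in S^2:\|x-\alpha\|\le r\}$. For $r\le 2$ this cap covers the
proportion $r^2/4$ of the sphere.

\begin{thm}\label{th:main}
Let $0<\theta<2/7$ and $\eps>0$. There exist $\delta>0$ and a set
$\mathcal E\subset\mathbb N$ with
$$
|\mathcal E\cap[1,X]|\ll_{\theta,\eps}X^{7\theta/2+\eps}\qquad (X\ge1)
$$
such that for every odd $q\notin\mathcal E$, every $\alpha\in S^2$ and every
$r\in[q^{-\theta},2]$,
$$
\frac{|\cR(q)\cap B(\alpha,r)|}{|\cR(q)|}=\frac{r^2}{4}\,\big(1+O_{\theta,\eps}(q^{-\delta})\big).
$$
\end{thm}

The exceptional set does not depend on the cap, and its size has a power saving
when $\eps$ is small. Hence, for each $\eps>0$, the bound
$\rho(q)\le q^{-2/7+\eps}$ holds for almost all odd integers $q$ and for almost all
primes $q$.

One can also fix the radius and count all the denominators which leave a hole of
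that size. By \eqref{eq:known} there are $O(r^{-4-\eps})$ of them.

\begin{thm}\label{th:holes}
For $0<r\le1$ and $\eps>0$,
$$
\#\{q \text{ odd}\;:\;\rho(q)>r\}\ll_\eps r^{-7/2-\eps}.
$$
\end{thm}

When the centre of the hole is fixed as well, we obtain the optimal exponent, with no
Diophantine condition on the centre.

\begin{thm}\label{th:point}
For $0<r\le1$ and $\eps>0$, uniformly in $\alpha\in S^2$,
$$
\#\{q \text{ odd}\;:\;d_q(\alpha)>r\}\ll_\eps r^{-2-\eps}.
$$
\end{thm}

To see that the exponent is optimal, note that there are $O(N^2)$ rational points
with denominator at most $N$. The number of $q\le N$ with $d_q(\alpha)\le r$ is
therefore $O(N^2r^2)$ on average over $\alpha$, and this is less than $N/4$ when $N$ is
a small multiple of $r^{-2}$.

Theorem \ref{th:point} is a Dirichlet theorem with restricted denominators. Indeed, if
$\mathcal Q$ is \emph{any} set of $N$ odd positive integers, it gives
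$$
\min_{q\in\mathcal Q}d_q(\alpha)\ll_\eps N^{-1/2+\eps}\qquad\text{for every }\alpha\in S^2 .
$$
For instance, the points with prime denominator at most $X$ are
$O(X^{-1/2+\eps})$-dense. The exponent $1/2$ is best possible even if all
denominators up to $X$ are allowed, because no other such point is at distance less
than $\sqrt{2/X}$ from $(0,0,1)$.

The distribution of Hecke orbits on the sphere was first studied in \cite{LPS}, and
the equidistribution of rational points was treated by Duke \cite{Duke}. Ghosh,
Gorodnik and Nevo \cite{GGN} made spectral bounds into a general method for intrinsic
approximation on homogeneous varieties. For denominators which are powers of a prime
$\ell\equiv1\bmod4$, their results on $S^2$ give the exponent $1/2$ at almost every
point and $1/4$ at every point. The work closest to ours is that of Burrin and
Gr\"obner \cite{BG}, who study the small-scale equidistribution and the covering radius of the sets
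$\cR(q)$ themselves. The expected exponent $1/2$ is in line with the conjectures of
Bourgain, Sarnak and Rudnick \cite{BSR} on lattice points on spheres; see \cite{HR}
for progress on those. For lattice points on $S^d$ with $d\ge4$, the optimal covering exponent
was found by Sardari \cite{Sardari}. The problem on $S^3$ is related to quantum gates
\cite{PS}, and Browning, Kumaraswamy and Steiner \cite{BKS} solved it under a twisted
form of Linnik's conjecture on sums of Kloosterman sums.

Averaging over $q$ does not by itself improve \eqref{eq:known}. If we sum the optimal
bound of Theorem \ref{th:point} over the $r^{-2}$ possible centres, we recover
exactly $r^{-4}$. We use instead the fact that, if many denominators leave holes, then
many of them leave a hole at the same place. By the Hal\'asz--Montgomery method
\cite{Montgomery}, two such denominators $q,q'$ tend to make a twisted sum of the
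Kloosterman sums $S(q,q';c)$ large. This sum does not depend on the position of the
hole, and it depends essentially only on the product $qq'$. The range of the product is
long enough for us to estimate a fourth moment, which then controls all centres simultaneously.

The argument also needs a sharp bound, uniform in the centre, for the Petersson
norms of certain theta series. The idea of estimating such norms by counting pairs
of lattice points of equal length is taken from Steiner \cite{Steiner} and Khayutin, Nelson and
Steiner \cite{KNS}. We solve the counting problem which arises here by means of
Hermitian forms over $\bZ[i]$. Deligne's theorem is not used.

We do not reach the expected exponent $1/2$ for $\rho(q)$. Nor do we improve
\eqref{eq:known} for an individual $q$, or along a sequence as thin as the powers
of a prime.

\subsection*{Organisation of the paper}
In Section \ref{sec:notation} we parametrise $\cR(q)$ and recall what we need about
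cusp forms. Section \ref{sec:theta} expresses the Weyl sums on the sphere through theta
series and bounds their norms. Section \ref{sec:fourth} treats the fourth moment
of the sums of Kloosterman sums. The three theorems are deduced in Section \ref{sec:proof}.

\section{Notation}\label{sec:notation}

We write $e(x):=e^{2\pi ix}$, $\tau$ for the divisor function, and $\sigma$ for the
rotation-invariant probability measure on $S^2$. In estimates, $\eps$ is an
arbitrarily small positive number which may change from line to line. Implied
constants may depend on $\eps$, but never on a point of the sphere. The Legendre
polynomials $P_k$ are normalised by $P_k(1)=1$. Thus $|P_k|\le1$ on $[-1,1]$, and
the functions $x\mapsto\sqrt{2k+1}\,P_k(\alpha\cdot x)$ are orthonormal in $L^2(\sigma)$.

For a nonzero $v=(a,c)\in\bC^2$ we consider the Hopf map
$$
p(v):=\big(2\operatorname{Re}(a\bar c),\,2\operatorname{Im}(a\bar c),\,|a|^2-|c|^2\big),
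\qquad [v]:=\frac{p(v)}{\|v\|^2}\in S^2 .
$$
It satisfies
\begin{equation}\label{eq:chord}
\big\|[v]-[w]\big\|=\frac{2|\det(v,w)|}{\|v\|\,\|w\|}.
\end{equation}
Let $q$ be odd and $p/q\in\cR(q)$. Exactly one coordinate of $p$ is odd; suppose it is $p_3$.
The Hermitian matrix with diagonal entries $(q\pm p_3)/2$ and off-diagonal entries
$(p_1\pm ip_2)/2$ has rank one and entries in $\bZ[i]$. It therefore equals
$t\,vv^*$, where $v\in\bZ[i]^2$ has coprime coordinates and $t\in\mathbb N$, and $t=1$
because $p$ is primitive. Thus $p=p(v)$, with $v$ unique up to the four units.
Conversely, $p(v)$ is primitive and has odd third coordinate whenever $v$ has
coprime coordinates and $\|v\|^2$ is odd.

Let $\kappa$ be the cyclic permutation of the coordinates of $\bR^3$. M\"obius
inversion in $\bZ[i]$ now gives, for odd $q$ and any function $\varphi$ on $S^2$,
\begin{equation}\label{eq:mobius}
\sum_{x\in\cR(q)}\varphi(x)=\frac14\sum_{j=0}^2\sum_{D\mid q}\beta(D)
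\sum_{\substack{v\in\bZ[i]^2\\ \|v\|^2=q/D}}\varphi\big(\kappa^j[v]\big).
\end{equation}
Here $\beta(D)$ is the sum of the M\"obius function over the ideals of norm $D$, so
that $|\beta(D)|\le\tau(D)$. With $\varphi=1$, Jacobi's four-square theorem yields
\begin{equation}\label{eq:size}
|\cR(q)|=6q\prod_{\substack{\ell\mid q\\ \ell\text{ prime}}}\Big(1-\frac{(-1)^{(\ell-1)/2}}{\ell}\Big)=q^{1+o(1)}.
\end{equation}

We call a real polynomial
$$
\Phi=\sum_{k\ge0}(2k+1)\,b_k\,P_k
$$
\emph{admissible} if $b_0=1$ and $|b_k|\le3$ for all $k$. This holds if the function
$x\mapsto\Phi(\alpha\cdot x)$ has integral $1$ and $L^1$-norm at most $3$. All our
estimates are uniform in the admissible polynomial $\Phi$. For positive integers $n$ and $K$ we put
$$
A_k(n,\alpha):=\sum_{\substack{v\in\bZ[i]^2\\ \|v\|^2=n}}P_k\big(\alpha\cdot[v]\big),
\qquad
W_K(n,\alpha):=\sum_{K\le k<2K}(2k+1)\,b_k\,A_k(n,\alpha).
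$$

For $k\ge1$ let $\cF_k$ be an orthonormal basis of the cusp forms of weight $2k+2$
for $\Gamma_0(4)$, with respect to
$\langle f,f\rangle=\int_{\Gamma_0(4)\backslash\mathbb H}|f|^2y^{2k}\,dx\,dy$.
We normalise the Fourier coefficients by
\begin{equation}\label{eq:fourier}
f(z)=\sum_{n\ge1}\Big(\frac{(4\pi n)^{2k+1}}{(2k)!}\Big)^{1/2}\psi_f(n)\,e(nz).
\end{equation}
The Petersson formula \cite[Chapter 14]{IK} then reads
\begin{equation}\label{eq:petersson}
\sum_{f\in\cF_k}\psi_f(m)\overline{\psi_f(n)}=\delta_{m,n}
+2\pi(-1)^{k+1}\sum_{4\mid c}\frac{S(m,n;c)}{c}\,J_{2k+1}\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
\end{equation}
For Kloosterman sums we use Weil's bound
$|S(m,n;c)|\le\tau(c)(m,n,c)^{1/2}c^{1/2}$ and the identity of Selberg and
Kuznetsov \cite{Kuznetsov},
\begin{equation}\label{eq:selberg}
S(m,n;c)=\sum_{d\mid(m,n,c)}d\,S\big(mn/d^2,1;c/d\big).
\end{equation}
For Theorem \ref{th:point} we also need the large sieve of Deshouillers and
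Iwaniec \cite[Theorem 2]{DI}: for $K\ge1$, $N\ge1/2$ and complex numbers $z_n$,
\begin{equation}\label{eq:DI}
\sum_{1\le k<2K}(2k+1)\sum_{f\in\cF_k}\Big|\sum_{N<n\le2N}z_n\psi_f(n)\Big|^2
\ll\big(K^2+N^{1+\eps}\big)\sum_{N<n\le 2N}|z_n|^2 .
\end{equation}

\section{Rational points and theta series}\label{sec:theta}

In this section $\alpha\in S^2$ and the integer $K\ge1$ are fixed. We first count pairs of
lattice vectors of equal length whose images lie in the same thin zone around
$\alpha$. For $j\ge1$, let $Z_j$ be the set of points of $S^2$ whose angle with
$\alpha$ lies in $[(j-1)/K,\,j/K)$, and put
$$
N(n,j):=\#\big\{v\in\bZ[i]^2\;:\;\|v\|^2=n,\ [v]\in Z_j\big\}.
$$

\begin{lem}\label{lem:pairs}
For $1\le M\le8K$ and $1\le J\le3K$,
$$
\sum_{M\le n<2M}\ \sum_{J\le j<2J}N(n,j)^2\ll MJK^\eps .
$$
\end{lem}

\begin{proof}
Set $U:=MJ/K$. Then $U\ll K$ and $U^2\ll MJ$, so it suffices to prove the bound
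$(M+U^2)K^\eps$. The sum counts pairs $(v,v')$ with $\|v\|^2=\|v'\|^2\in[M,2M)$ such
that $[v]$ and $[v']$ lie in a common zone $Z_j$ with $J\le j<2J$. The vector
$p(v')$ determines the absolute values of both coordinates of $v'$, so it
determines $v'$ up to $O(K^\eps)$ choices. It is therefore enough to count the pairs $(v,p(v'))$.

Choose a unit vector $v_\alpha\in\bC^2$ with $[v_\alpha]=\alpha$. By \eqref{eq:chord},
$v$ lies in the convex body
$$
\Omega:=\big\{w\in\bC^2\;:\;\|w\|^2\le2M,\ \ |\det(w,v_\alpha)|^2\le2MJ^2/K^2\big\},
$$
which is invariant under multiplication by $i$ and has volume $O(U^2)$. Let
$\Lambda\subset\bZ[i]^2$ be a $\bZ[i]$-submodule of finite index. If
$\Lambda\cap\Omega$ spans $\bC^2$ over $\bC$, then it also spans over $\bR$, and the
number of its points is at most a constant times the volume of $\Omega$ divided by
the covolume of $\Lambda$. Hence
\begin{equation}\label{eq:alternative}
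|\Lambda\cap\Omega|\ll\frac{U^2}{[\bZ[i]^2:\Lambda]}
\qquad\text{or}\qquad
\Lambda\cap\Omega\subset\bZ[i]\,v_0\ \text{ for some } v_0\in\Lambda .
\end{equation}
Taking $\Lambda=\bZ[i]^2$, we see that there are $O(U^2+M)$ choices of $v$ in all.
This deals with the pairs for which $p(v)=p(v')$.

For the other pairs write $p(v)-p(v')=tu$, with $u\in\bZ^3$ primitive and
$t\in\mathbb N$. The function $x\mapsto\alpha\cdot x$ varies by at most $2J/K^2$ on
$Z_j$, so
\begin{equation}\label{eq:slab}
t\|u\|\ll U\qquad\text{and}\qquad|\alpha\cdot u|\ll U/K\ll1 .
\end{equation}
Fix $u$, and put $m:=\|u\|^2$ and $h(w):=u\cdot p(w)$. The equality
$\|p(v)-tu\|=\|p(v)\|$ says that
$$
2h(v)=tm .
$$
Thus $v$ and $u$ determine $p(v')$. If $m_0$ is the odd part of $m$, then
\begin{equation}\label{eq:h}
m_0\mid h(v)\qquad\text{and}\qquad0<h(v)\ll U\sqrt m .
\end{equation}
Since $u$ is primitive, $4\nmid m$, and so $m_0\ge m/2$.

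We claim that $\{w\in\bZ[i]^2:m_0\mid h(w)\}$ is a union of at most $\tau(m_0)$
submodules, each of index at least $m_0$. Note that $h$ is a Hermitian form over
$\bZ[i]$ of determinant $-m$. Let $\ell^s$ be a prime power exactly dividing $m_0$.
One of the values
$$
h(1,0)=u_3,\qquad h(1,1)=2u_1,\qquad h(i,1)=2u_2
$$
is prime to $\ell$. Call it $a$, and extend the corresponding vector to a basis of
$\bZ[i]^2$. In the coordinates $(x,y)$ of this basis,
$$
a\,h=|ax+by|^2-m|y|^2\qquad\text{for some }b\in\bZ[i].
$$
So $\ell^s$ divides $h$ if and only if it divides $|ax+by|^2$. The Gaussian integers
with norm divisible by $\ell^s$ form the ideal $(\ell^{\lceil s/2\rceil})$ if
$\ell$ is inert, and the union of the $s+1$ ideals
$\mathfrak l^{\,j}\bar{\mathfrak l}^{\,s-j}$ if $(\ell)=\mathfrak l\bar{\mathfrak l}$ is split. As
$\ell\nmid a$, the preimage of each of these ideals under $(x,y)\mapsto ax+by$ has
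index a power of $\ell$ which is at least $\ell^s$. Intersecting over the
primes $\ell\mid m_0$ proves the claim.

Let $\Lambda$ be one of these submodules. In the first case of
\eqref{eq:alternative}, it contains $O(U^2/m)$ of our vectors $v$. In the second case
they have the form $v=\zeta v_0$, with $h(v)=|\zeta|^2h(v_0)$. If there is any such
$v$, then $h(v_0)$ is a positive multiple of $m_0$, and \eqref{eq:h} gives
$|\zeta|^2\ll U/\sqrt m$. Since $\sqrt m\ll U$, there are again $O(U^2/m)$ choices.

Each $u$ therefore contributes $O(K^\eps U^2\|u\|^{-2})$ pairs. For $T\ge1$, the slab
$|\alpha\cdot u|\ll1$ contains $O(T^2)$ integer vectors of length at most $T$. So the
sum of $\|u\|^{-2}$ over the vectors allowed by \eqref{eq:slab} is $O(\log 2K)$, and
the lemma follows.
\end{proof}

\begin{prop}\label{prop:theta}
There are complex numbers $\gamma_f(\alpha)$ such that, for all $k,n\ge1$,
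\begin{equation}\label{eq:expansion}
A_k(n,\alpha)=\sqrt n\sum_{f\in\cF_k}\gamma_f(\alpha)\,\psi_f(n),
\end{equation}
and
\begin{equation}\label{eq:gamma}
\sum_{K\le k<2K}(2k+1)\sum_{f\in\cF_k}|\gamma_f(\alpha)|^2\ll K^{2+\eps}.
\end{equation}
\end{prop}

\begin{proof}
Identify $\bC^2$ with $\bR^4$. The Hopf map satisfies
$\Delta(F\circ p)=4\|v\|^2(\Delta F)\circ p$ for smooth functions $F$ on $\bR^3$. Hence
$Y(v):=\|v\|^{2k}P_k(\alpha\cdot[v])$ is a harmonic homogeneous polynomial of degree
$2k$, and
$$
\Theta(z):=\sum_{v\in\bZ^4}Y(v)\,e(\|v\|^2z)=\sum_{n\ge1}n^kA_k(n,\alpha)\,e(nz)
$$
is a cusp form of weight $2k+2$ for $\Gamma_0(4)$; see \cite[Chapter 10]{Iwaniec}.
Expanding it in the basis $\cF_k$ and comparing with \eqref{eq:fourier}, we obtain
\eqref{eq:expansion}, with
$$
\sum_{f\in\cF_k}|\gamma_f(\alpha)|^2=\frac{(4\pi)^{2k+1}}{(2k)!}\,\langle\Theta,\Theta\rangle .
$$

Let $\Lambda_0:=\bZ^4$ and $\Lambda_1:=\bZ^4+(\frac12,\frac12,\frac12,\frac12)$. On both sets
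$\|v\|^2$ is an integer. For $s=0,1$ put
$$
\vartheta_s(z):=\sum_{v\in\Lambda_s}Y(v)\,e^{\pi i\|v\|^2z},
\qquad
A_k^{(s)}(n):=\sum_{v\in\Lambda_s,\ \|v\|^2=n}P_k\big(\alpha\cdot[v]\big).
$$
Then $\Theta(z)=\vartheta_0(2z)$, and Poisson summation gives
$$
|\vartheta_0(-1/z)|=|z|^{2k+2}|\vartheta_0(z)|,\qquad
|\vartheta_0(1-1/z)|=|z|^{2k+2}|\vartheta_1(z)|.
$$
The map $z\mapsto2z$ conjugates $\Gamma_0(4)$ to $\Gamma(2)$, which has index two
in the group generated by $z\mapsto z+2$ and $z\mapsto-1/z$. A fundamental domain for
the latter group consists of the images of the standard modular domain under $z$,
$z+1$ and $1-1/z$. We enlarge the standard domain to the strip $|x|\le1$,
$y\ge\sqrt3/2$ and apply Parseval's identity in $x$. This gives, with an absolute implied constant,
$$
\langle\Theta,\Theta\rangle\ll2^{-2k}\sum_{s=0,1}\sum_{n\ge1}n^{2k}\big|A_k^{(s)}(n)\big|^2
\int_{\sqrt3/2}^\infty y^{2k}e^{-2\pi ny}\,dy,
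$$
and therefore
$$
\sum_{f\in\cF_k}|\gamma_f(\alpha)|^2\ll\sum_{s=0,1}\sum_{n\ge1}\frac{|A_k^{(s)}(n)|^2}{n}
\cdot\frac1{(2k)!}\int_{\sqrt3\pi n}^\infty t^{2k}e^{-t}\,dt .
$$
The last factor is at most $\min(1,\,2^{2k+1}e^{-\sqrt3\pi n/2})$, which is at most
$e^{-n}$ when $k<2K<n$. So the terms with $n>2K$ contribute $O(K^2)$ to
\eqref{eq:gamma}.

In the remaining terms we replace $v\in\Lambda_1$ by $2v\in\bZ^4$. We also separate
the two hemispheres centred at $\pm\alpha$, using $P_k(-t)=(-1)^kP_k(t)$. It then suffices to show that
\begin{equation}\label{eq:goal}
\sum_{n\le8K}\frac1n\sum_{k<2K}(2k+1)\Big|\sum_{v\in V_n}P_k\big(\alpha\cdot[v]\big)\Big|^2\ll K^{2+\eps},
\end{equation}
where $V_n$ is any set of vectors $v\in\bZ[i]^2$ with $\|v\|^2=n$ and $\alpha\cdot[v]\ge0$.

Let $F$ be a polynomial of degree less than $2K$ in $\alpha\cdot x$, with
$\|F\|_{L^2(\sigma)}=1$. Then $\sup|F|\le2K$ and $\|\nabla F\|_{L^2(\sigma)}\le2K$. We claim that
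\begin{equation}\label{eq:zones}
\sum_{1\le j\le\pi K/2+1}\frac{j}{K^2}\,\sup_{Z_j}|F|^2\ll1 .
\end{equation}
The term $j=1$ is at most $4$. For the other terms, regard $F$ as a function of the
angle $\phi$ on the interval $I=[(j-1)/K,\,j/K]$. On this interval $\sin\phi\asymp j/K$, and
$$
\sup_I|F|^2\le2K\int_I|F|^2\,d\phi+\frac2K\int_I|F'|^2\,d\phi .
$$
Hence the $j$-th term is $\ll\int_{Z_j}(|F|^2+K^{-2}|\nabla F|^2)\,d\sigma$, which
proves \eqref{eq:zones}.

By duality, the sum over $k$ in \eqref{eq:goal} is the supremum of
$|\sum_{v\in V_n}F([v])|^2$ over all such $F$. By the Cauchy--Schwarz inequality and
\eqref{eq:zones}, the left-hand side of \eqref{eq:goal} is therefore
$$
\ll K^2\sum_{n\le8K}\ \sum_{j\le3K}\frac{N(n,j)^2}{nj}.
$$
We split both sums into dyadic ranges, and \eqref{eq:goal} follows from Lemma \ref{lem:pairs}.
\end{proof}

\section{Fourth moment estimates}\label{sec:fourth}

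Fix a smooth function $g\ge0$ on $\bR$, supported in $[1,5]$, with $g\ge1$ on $[2,4]$.
Summing \eqref{eq:petersson} over the weights, we obtain
\begin{equation}\label{eq:gram}
\sum_{k\ge1}(2k+1)\,g\Big(\frac{2k+1}{K}\Big)\sum_{f\in\cF_k}\psi_f(m)\overline{\psi_f(n)}
=H_K\,\delta_{m,n}+E_K(m,n),
\end{equation}
where $H_K\ll K^2$ and
$$
E_K(m,n):=\sum_{4\mid c}\frac{S(m,n;c)}{c}\,G\Big(\frac{4\pi\sqrt{mn}}c\Big),
\qquad
G(x):=2\pi i\sum_{\nu\text{ odd}}i^\nu\,\nu\,g(\nu/K)\,J_\nu(x).
$$
Since $|J_\nu(x)|\le\min(1,x)$ for $\nu\ge1$ and $x>0$, Weil's bound gives
\begin{equation}\label{eq:weil}
E_K(n,n)\ll K^2n^{1/2+\eps}.
\end{equation}
In this section we estimate the fourth moment of $E_K(m,n)$ over $m$ and $n$. We need two
properties of $G$.

\begin{lem}\label{lem:bessel}
There is a Schwartz function $w$, depending only on $g$, such that
\begin{equation}\label{eq:G1}
G(x)=K\int_\bR w(s)\,\sin\big(x\cos(s/K)\big)\,ds .
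\end{equation}
Moreover, if $A\in\mathbb N$ and $K\ge2A$, then for $x>0$,
\begin{equation}\label{eq:G2}
G(x)\ll_AK^2\,(x/K^2)^A .
\end{equation}
\end{lem}

\begin{proof}
Define $w$ by $-2\pi t\,g(t)=\int_\bR w(s)e^{ist}\,ds$. Then \eqref{eq:G1} follows from the
expansion
$$
\sum_{\nu\in\bZ\text{ odd}}i^\nu J_\nu(x)e^{i\nu t}=i\sin(x\cos t).
$$
Next let $a$ be a smooth function with compact support in $(0,\infty)$. The recurrence
$2\nu J_\nu(x)=x(J_{\nu-1}(x)+J_{\nu+1}(x))$ gives
$$
\sum_{\nu\equiv j\,(2)}i^\nu a(\nu)J_\nu(x)
=\frac{ix}2\sum_{\nu\equiv j+1\,(2)}i^\nu\Big(\frac{a(\nu+1)}{\nu+1}-\frac{a(\nu-1)}{\nu-1}\Big)J_\nu(x).
$$
We apply this $A$ times, starting from $a(\nu)=\nu g(\nu/K)$, whose derivative of order $l$ is
$O_l(K^{1-l})$. The supports stay within $[K/2,6K]$, and each step improves the
bounds for the coefficient function and its derivatives by a factor $K^{-2}$. We end with
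$O(K)$ terms of size $O_A(x^AK^{1-2A})$, which proves \eqref{eq:G2}.
\end{proof}

\begin{lem}\label{lem:kloosterman}
Let $N,C\ge1$ and $\lambda\in[-1,1]$, and let $\mathcal C$ be a set of integers in $[C,2C]$. Then
$$
\sum_{N\le n\le2N}\Big|\sum_{c\in\mathcal C}\frac{S(n,1;c)}{c}\,e\Big(\frac{2\lambda\sqrt n}{c}\Big)\Big|^4
\ll NC^\eps+C^4+C^{7/2}N^{1/4}.
$$
\end{lem}

\begin{proof}
Insert a weight $\chi(n/N)$, where $\chi\ge0$ is smooth, supported in $[1/2,3]$ and
at least $1$ on $[1,2]$. Expanding the fourth power and opening the Kloosterman sums,
we bound the left-hand side by
\begin{equation}\label{eq:opened}
\sum_{c_1,\dots,c_4\in\mathcal C}\frac1{c_1c_2c_3c_4}
\sum_{\substack{a_i\bmod c_i\\ 1\le i\le 4}}\Big|\sum_n\chi(n/N)\,e\big(\xi n+2\omega\sqrt n\big)\Big|,
\end{equation}
where the $a_i$ now run over all residue classes, and
$$
\xi:=\frac{a_1}{c_1}+\frac{a_2}{c_2}-\frac{a_3}{c_3}-\frac{a_4}{c_4},\qquad
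\omega:=\lambda\Big(\frac1{c_1}+\frac1{c_2}-\frac1{c_3}-\frac1{c_4}\Big).
$$
Fix $c_1,\dots,c_4$. Let $l$ be their least common multiple, and put
$Z:=1+|\omega|\sqrt N$, so that $Z\ll1+\sqrt N/C$. By Poisson summation, the sum over
$n$ equals $N\sum_{j\in\bZ}I(N(\xi-j))$, where
$$
I(y):=\int_0^\infty\chi(t)\,e\big(yt+2\omega\sqrt{Nt}\big)\,dt .
$$
The second derivative test, or the trivial bound if $Z\le2$, gives
$I(y)\ll Z^{-1/2}$. For $|y|\ge10Z$, two integrations by parts give $I(y)\ll y^{-2}$. Thus
$$
I(y)\ll Z^{-1/2}\,(1+|y|/Z)^{-2}\qquad\text{for all }y\in\bR .
$$
The map $(a_1,\dots,a_4)\mapsto\xi\bmod1$ is a homomorphism onto $l^{-1}\bZ/\bZ$. So
$\xi-j$ takes each value in $l^{-1}\bZ$ exactly $c_1c_2c_3c_4/l$ times, and our
quadruple of moduli contributes to \eqref{eq:opened} at most
$$
\frac Nl\sum_{h\in\bZ}\Big|I\Big(\frac{Nh}l\Big)\Big|
\ll\frac{N}{lZ^{1/2}}\Big(1+\frac{lZ}N\Big)\le\frac Nl+Z^{1/2}.
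$$
At most $\tau(l)^4$ quadruples have a given least common multiple $l\le16C^4$. The
first term therefore sums to $O(NC^\eps)$, and the second sums to
$O(C^4+C^{7/2}N^{1/4})$.
\end{proof}

\begin{prop}\label{prop:fourth}
Let $X^{1/10}\le K\le X$ and $1\le Y\le X$. Then
$$
\sum_{\substack{m,n\le Y\\ m,n\text{ odd}}}|E_K(m,n)|^4\ll X^\eps\big(Y^2K^4+Y^4K^{-3}\big).
$$
\end{prop}

\begin{proof}
We may assume that $X$, and hence $K$, is large in terms of $\eps$. Put
$T(n):=E_K(n,1)$. We first show that, for $1\le N\le X^2$,
\begin{equation}\label{eq:T}
\sum_{N\le n\le2N}|T(n)|^4\ll X^\eps\big(NK^4+N^2K^{-3}\big).
\end{equation}
Let $C_0:=X^\eps N^{1/2}K^{-2}$. By \eqref{eq:G2} and the trivial bound for
Kloosterman sums, the moduli $c>C_0$ contribute $O_A(K^2(1+C_0)X^{-\eps A})$ to $T(n)$ for every $A\ge2$.
This is $O(1)$ for a suitable $A=A(\eps)$.

We split the moduli $c\le C_0$ into $O(\log X)$ dyadic ranges. In each range we insert
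\eqref{eq:G1} and write the sine in terms of $e(2\lambda\sqrt n/c)$ with
$\lambda=\pm\cos(s/K)$. By Minkowski's inequality and Lemma \ref{lem:kloosterman}, the
left-hand side of \eqref{eq:T} is
$$
\ll X^\eps K^4\big(N+C_0^4+C_0^{7/2}N^{1/4}\big).
$$
This gives \eqref{eq:T} after renaming $\eps$.

Now let $m,n$ be odd. For $d\mid(m,n,c)$ we have $4\mid c$ if and only if
$4\mid c/d$, so \eqref{eq:selberg} implies that
$$
E_K(m,n)=\sum_{d\mid(m,n)}T(mn/d^2).
$$
By H\"older's inequality and the divisor bound, the sum in the proposition is
$$
\ll X^\eps\sum_{d\le Y}\ \sum_{l\le(Y/d)^2}|T(l)|^4 .
$$
It remains to apply \eqref{eq:T} in dyadic ranges and to sum over $d$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first bound the number of $n$ for which the Weyl sum $W_K(n,\cdot)$ is large
somewhere on the sphere. We then pass to the sets $\cR(q)$, and finally choose the
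polynomial $\Phi$.

\subsection{Large values of Weyl sums}

Let $\alpha\in S^2$, let $\cB$ be a finite set of positive integers, and let $z_n$ be the
sign of the real number $W_K(n,\alpha)$. By \eqref{eq:expansion},
$$
\sum_{n\in\cB}\frac{|W_K(n,\alpha)|}{\sqrt n}
=\sum_{K\le k<2K}(2k+1)\,b_k\sum_{f\in\cF_k}\gamma_f(\alpha)\sum_{n\in\cB}z_n\psi_f(n).
$$
We apply the Cauchy--Schwarz inequality in $(k,f)$. The first factor is bounded by
\eqref{eq:gamma}. In the second factor we may insert the weight $g((2k+1)/K)$ by
positivity, and then use \eqref{eq:gram}. The result is the Hal\'asz--Montgomery
inequality
\begin{equation}\label{eq:HM}
\Big(\sum_{n\in\cB}\frac{|W_K(n,\alpha)|}{\sqrt n}\Big)^2
\ll K^{2+\eps}\Big(K^2|\cB|+\sum_{m,n\in\cB}|E_K(m,n)|\Big).
\end{equation}
Its right-hand side does not involve $\alpha$. For $\cB=\{n\}$, together with
\eqref{eq:weil}, it gives the crude bound
\begin{equation}\label{eq:crude}
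W_K(n,\alpha)\ll K^{2+\eps}n^{3/4+\eps}.
\end{equation}

\begin{prop}\label{prop:large}
Let $X^{1/10}\le K\le X$, $1\le Y\le X$ and $V>0$. The number $R$ of odd $n\le Y$ with
$\max_{\alpha\in S^2}|W_K(n,\alpha)|\ge V$ satisfies
$$
R\ll X^\eps\Big(\frac{YK^6}{V^2}+\frac{Y^3K^7+Y^4K^{7/2}}{V^4}\Big).
$$
\end{prop}

\begin{proof}
Choose a set $\mathcal A\subset S^2$ of $O(K^2)$ points such that every point of the
sphere is within angle $1/(4K)$ of $\mathcal A$. On each great circle,
$W_K(n,\cdot)$ is a trigonometric polynomial of degree less than $2K$. By Bernstein's
inequality, each of the $R$ integers $n$ therefore satisfies $|W_K(n,\alpha)|\ge V/2$ for some
$\alpha\in\mathcal A$. Choosing one such $\alpha$ for each $n$, we partition these
integers into sets $\cB_\alpha$. Put
$$
P:=\sum_{\alpha\in\mathcal A}|\cB_\alpha|^2,\qquad\text{so that}\qquad R^2\ll K^2P .
$$
We apply \eqref{eq:HM} to each $\cB_\alpha$ and sum over $\alpha$. The sets
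$\cB_\alpha\times\cB_\alpha$ are disjoint and contain $P$ pairs in total. Hence
H\"older's inequality gives
$$
\frac{PV^2}{Y}\ll K^{2+\eps}\big(K^2R+P^{3/4}\mathcal M^{1/4}\big),
$$
where $\mathcal M$ is the fourth moment in Proposition \ref{prop:fourth}.

If the first term on the right is the larger one, then
$R^2\ll K^2P\ll X^\eps YK^6V^{-2}R$, and so $R\ll X^\eps YK^6V^{-2}$. Otherwise
$P\ll X^\eps(YK^2V^{-2})^4\mathcal M$, and Proposition \ref{prop:fourth} gives
\[
R\ll KP^{1/2}\ll X^\eps\,\frac{Y^2K^5}{V^4}\,\big(YK^2+Y^2K^{-3/2}\big).\qedhere
\]
\end{proof}

\subsection{Smoothed counts of rational points}

For an admissible polynomial $\Phi$ and odd $q$, define
$$
\cD_\Phi(q,\alpha):=\frac1{|\cR(q)|}\sum_{x\in\cR(q)}\Phi(\alpha\cdot x)\;-\;1 .
$$

\begin{prop}\label{prop:smooth}
Let $L\ge1$ and $X\ge2$, and let $\Phi$ be admissible of degree at most $L$. Let $q$
run over the odd integers in $(X/2,X]$.
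\begin{enumerate}
\item[(i)] If $X\ge L^{10}$, then $\cD_\Phi(q,\alpha)\ll X^{-1/25}$ for all $q$ and $\alpha$.
\item[(ii)] If $X\ge L^{7/2}$ and $X^{-1/25}\le\eta\le1$, then
$$
\#\Big\{q\;:\;\max_{\alpha\in S^2}|\cD_\Phi(q,\alpha)|\ge\eta\Big\}\ll X^\eps\,\eta^{-4}L^{7/2}.
$$
\item[(iii)] If $X\ge L^2$, then $\sum_q|\cD_\Phi(q,\alpha)|^2\ll X^\eps L^2$ for every $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply \eqref{eq:mobius} to $\varphi(x)=\Phi(\alpha\cdot x)-1$ and split the degrees
$1\le k\le L$ into dyadic ranges. By \eqref{eq:size} and the divisor bound,
\begin{equation}\label{eq:reduce}
\cD_\Phi(q,\alpha)\ll X^{-1+\eps}\max_{j,\,D,\,K}\big|W_K(q/D,\kappa^{-j}\alpha)\big|,
\end{equation}
where $j\in\{0,1,2\}$, $D\mid q$, and $K\le L$ is a power of two. For $K\le X^{1/10}$
and $n\le X$, the bound \eqref{eq:crude} gives
\begin{equation}\label{eq:smallK}
W_K(n,\alpha)\ll X^{19/20+\eps}.
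\end{equation}
This proves (i).

For (ii) we may assume that $\eps$ is small and that $X$ is large in terms of $\eps$.
By \eqref{eq:reduce}, each $q$ that we count has the form $Dn$, where
$$
\max_{\alpha\in S^2}|W_K(n,\alpha)|\ge V:=\eta X^{1-\eps}
$$
for some power of two $K\le L$. Since $V\ge X^{24/25-\eps}$, it follows from \eqref{eq:smallK} that
$K>X^{1/10}$. For given $D$ and $K$, Proposition \ref{prop:large} with $Y=X/D$
bounds the number of such $n$ by
$$
\ll\frac{X^\eps}{\eta^4D}\Big(\frac{K^7}X+K^{7/2}\Big)\ll\frac{X^\eps L^{7/2}}{\eta^4D}.
$$
Here we used $K^{7/2}\le L^{7/2}\le X$. Summing over $D\le X$ and over $K$ proves (ii).

For (iii), we combine the dual form of \eqref{eq:DI} with Proposition
\ref{prop:theta}. For $K\le L\le X^{1/2}$ and $1\le Y\le X$, this gives
$$
\sum_{n\le Y}|W_K(n,\alpha)|^2\ll X^\eps\,YK^2(K^2+Y)\ll X^{1+\eps}\,YL^2 .
$$
We square \eqref{eq:reduce}, replace the maximum by a sum, and use this estimate
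with $Y=X/D$. The sum over $D\le X$ costs only a logarithm, and (iii) follows.
\end{proof}

\subsection{Completion of the proofs}

For $l\in\mathbb N$ we use the Jackson kernel
$$
\Phi_l(\cos\phi):=c_l\Big(\frac{\sin(l\phi/2)}{\sin(\phi/2)}\Big)^6,
$$
where $c_l\asymp l^{-4}$ is chosen so that $\int\Phi_l(\alpha\cdot x)\,d\sigma(x)=1$.
It is a polynomial of degree $3(l-1)$. It is nonnegative on $[-1,1]$, and hence
admissible. Moreover,
\begin{equation}\label{eq:jackson}
\Phi_l(\cos\phi)\ll\frac{l^2}{(1+l\phi)^6}\quad(0\le\phi\le\pi),
\qquad
\Phi_l(\cos\phi)\gg l^2\quad(0\le\phi\le1/l).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose $\delta\in(0,1/25)$ with $\theta+\delta<2/7$ and $8\delta<\eps$. Let $X$ be a
large power of two, and put $l:=\lceil X^{\theta+\delta}\rceil$. We apply Proposition
\ref{prop:smooth}(ii) with $L=3l$ and $\eta=X^{-\delta}$. It shows that, for all but
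$O(X^{7\theta/2+8\delta})$ odd $q\in(X/2,X]$, the uniform probability measure $\nu$
on $\cR(q)$ satisfies
\begin{equation}\label{eq:good}
\Big|\int\Phi_l(y\cdot x)\,d\nu(x)-1\Big|<X^{-\delta}\qquad\text{for all }y\in S^2 .
\end{equation}
Let $\mathcal E$ consist of these exceptions, for all such $X$, together with the
finitely many small $q$. It has the required size.

Suppose that \eqref{eq:good} holds, and let $B=B(\alpha,r)$ with
$q^{-\theta}\le r<2$; the case $r=2$ is trivial. Note that $rl\ge X^\delta$. Set
$$
F(x):=\int_B\Phi_l(y\cdot x)\,d\sigma(y).
$$
Integrating \eqref{eq:good} over $y\in B$, we obtain
$$
\int F\,d\nu=\frac{r^2}4\big(1+O(X^{-\delta})\big).
$$
By \eqref{eq:good} and the lower bound in \eqref{eq:jackson}, every cap of angular
radius $1/l$ has $\nu$-measure $O(l^{-2})$. So for $t\ge1/l$, the $t$-neighbourhood of
the circle $\partial B$ has $\nu$-measure $O(t(r+t))$. By the upper bound in \eqref{eq:jackson},
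$$
|F(x)-\mathbf 1_B(x)|\ll\big(1+l\operatorname{dist}(x,\partial B)\big)^{-4}.
$$
Summing over dyadic ranges of the distance, we conclude that
$$
\Big|\nu(B)-\int F\,d\nu\Big|\ll\sum_{j\ge0}2^{-4j}\,\frac{2^j}l\Big(r+\frac{2^j}l\Big)
\ll\frac rl\le r^2X^{-\delta}.
$$
Since $X/2<q\le X$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:holes} and \ref{th:point}]
By \eqref{eq:jackson}, we can choose an integer $l\asymp1/r$ such that
$$
\int\Phi_l(\alpha\cdot x)\,(1-\alpha\cdot x)\,d\sigma(x)\le r^2/4 .
$$
The function $\Phi_l(\alpha\cdot x)(r^2/2-1+\alpha\cdot x)$ then has integral at least
$r^2/4$ and $L^1$-norm at most $3r^2/4$. Hence a positive multiple $\Psi$ of the
polynomial $\Phi_l(t)(r^2/2-1+t)$ is admissible. Its degree is at most $L:=3l\asymp1/r$.

Since $\|\alpha-x\|^2=2-2\,\alpha\cdot x$, we have $\Psi(\alpha\cdot x)\le0$ outside
$B(\alpha,r)$. Therefore
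$$
d_q(\alpha)>r\quad\Longrightarrow\quad\cD_\Psi(q,\alpha)\le-1 .
$$
By Proposition \ref{prop:smooth}(i), this can happen only for $q\ll L^{10}$. We divide these
$q$ into $O(\log L)$ dyadic ranges $(X/2,X]$.

For Theorem \ref{th:holes}, the ranges with $X<L^{7/2}$ contain at most $L^{7/2}$
integers in total. By Proposition \ref{prop:smooth}(ii) with $\eta=1$, each of the
other ranges contains $O(L^{7/2+\eps})$ odd $q$ with $\rho(q)>r$.

For Theorem \ref{th:point}, the ranges with $X<L^2$ contain at most $L^2$ integers in
total. By Proposition \ref{prop:smooth}(iii), each of the other ranges contains
$O(L^{2+\eps})$ odd $q$ with $d_q(\alpha)>r$, uniformly in $\alpha$.
\end{proof}

\end{document}
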